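\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newcommand{\defin}[1]{\emph{#1}}
\newcommand{\ac}{\chi_{\mathrm{a}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\scol}{scol}
\DeclareMathOperator{\cl}{cl}

\title{\MakeUppercase{Acyclic Colouring of Minor-Free Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An acyclic colouring of a graph $G$ is a proper vertex colouring in which every cycle receives at least three colours. The acyclic chromatic number $\ac(G)$ is the least number of colours in such a colouring. We prove that every $K_t$-minor-free graph $G$ has $\ac(G)=O(t^{8/7}\log^2 t)$. This improves the $O(t^2)$ bound of van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz, and random graphs show that the exponent $8/7$ is best possible. The same method shows that the largest strong $2$-colouring number of a $K_t$-minor-free graph is $t^{4/3}$, up to a polylogarithmic factor.
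\end{abstract}

\section{Introduction}

A proper vertex colouring of a graph $G$ is \defin{acyclic} if no cycle of $G$ receives only two colours. The \defin{acyclic chromatic number} $\ac(G)$ is the least number of colours in an acyclic colouring of $G$.

This parameter has been studied on minor-closed classes ever since Gr\"unbaum \cite{grunbaum} introduced it. Borodin \cite{borodin} proved that five colours suffice for planar graphs. Alon, Mohar and Sanders \cite{ams} found the order of growth for graphs on surfaces, up to a logarithmic factor, using the work of Alon, McDiarmid and Reed \cite{amr} on graphs of bounded degree. (See \cite{ccp} for later bounds in terms of the degree.) Ne\v{s}et\v{r}il and Ossona de Mendez \cite{no} showed that $\ac$ is bounded on every proper minor-closed class. For $K_t$-minor-free graphs, the best bound we know of is $5\binom{t-1}{2}$, due to van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz \cite{hoqrs}. Table~\ref{previous} collects these results.

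\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|l|}\hline
Graph class & Upper bound & Lower bound & Ref.\\ \hline
Planar & $5$ & $5$ & \cite{borodin,grunbaum}\\
Maximum degree $\Delta$ & $O(\Delta^{4/3})$ & $\Omega(\Delta^{4/3}/\log^{1/3}\Delta)$ & \cite{amr}\\
Euler genus $g$ & $O(g^{4/7})$ & $\Omega(g^{4/7}/\log^{1/7}g)$ & \cite{ams}\\
$K_t$-minor-free & $O(t^2)$ & $\Omega(t^{8/7}/\log^{1/7}t)$ & \cite{hoqrs,amr}\\ \hline
\end{tabular}
\caption{Earlier bounds on the largest acyclic chromatic number in a class.}
\label{previous}
\end{table}

The lower bound in the last row comes from the random graphs of \cite{amr}. These have $n$ vertices, $O(n^{7/4}\log^{1/4}n)$ edges and acyclic chromatic number greater than $n/2$, and a graph with fewer than $\binom t2$ edges has no $K_t$ minor. So for the acyclic version of Hadwiger's problem, the correct exponent lies between $8/7$ and $2$. Our main result determines it.

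\begin{thm}\label{main}
There is a constant $c$ such that, for every integer $t\ge2$, every $K_t$-minor-free graph $G$ satisfies $\ac(G)\le c\,t^{8/7}\log^2t$.
\end{thm}

A factor of $\log^{15/7}t$ remains between Theorem~\ref{main} and the lower bound in the table.

The proof looks only at minors of small depth. An \defin{$r$-shallow minor} of $G$ is a simple graph obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$. Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over the non-empty $r$-shallow minors $H$ of $G$. Kostochka \cite{kostochka} and Thomason \cite{thomason} proved that $n$-vertex $K_t$-minor-free graphs have $O(nt\sqrt{\log t})$ edges, so Theorem~\ref{main} is the case $d=O(t\sqrt{\log t})$ of the next result.

\begin{thm}\label{shallow}
There is a constant $c$ such that, for every integer $d\ge2$, every graph $G$ with $\nabla_3(G)\le d$ satisfies $\ac(G)\le c\,d^{8/7}\log^{10/7}d$.
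\end{thm}

The bound of \cite{hoqrs} is really a bound on a larger parameter. Given a linear order of $V(G)$, say that $w$ \defin{reaches} $u\le w$ if $u=w$, or $uw\in E(G)$, or $u$ and $w$ have a common neighbour $v>w$. The \defin{strong $2$-colouring number} $\scol_2(G)$ is the least $k$ such that, in some order, no vertex reaches more than $k$ vertices. Greedy colouring gives $\ac(G)\le\scol_2(G)$ \cite{ky}. We find the exponent for this parameter too.

\begin{thm}\label{scol}
There is a constant $c$ such that, for every integer $d\ge2$, every graph $G$ with $\nabla_3(G)\le d$ satisfies $\scol_2(G)\le c\,d^{4/3}\log^5d$. In particular, $K_t$-minor-free graphs have strong $2$-colouring number $O(t^{4/3}\log^6t)$.
\end{thm}

To see that $4/3$ is optimal, consider the incidence graph of a projective plane of order $q$. It is $(q+1)$-regular and has $O(q^3)$ edges, so it is $K_t$-minor-free for some $t=O(q^{3/2})$. In any order of its $n$ vertices, convexity gives $\Omega(nq^2)$ three-vertex paths whose middle vertex comes last. There are no $4$-cycles, so these paths have distinct pairs of ends, and some vertex reaches $\Omega(q^2)=\Omega(t^{4/3})$ vertices. In particular, no bound on $\scol_2$ could give Theorem~\ref{main}.

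Our approach comes from the work of Iacono, Micek, Morin and Reed \cite{immr} on vertex rankings of degenerate graphs. They peel the graph into layers of geometrically decreasing size and give each layer its own palette. The only three-vertex paths that matter then have both ends in one layer and their centre in that layer or a lower one. They colour at random, with too few colours to separate the ends of all these paths, and show that the paths whose ends collide are thinly spread. These paths are then repaired through the colours of their \emph{centres}.

We follow the same plan with two additions. First, we push the centres of too many paths into higher layers, and a new extremal lemma (Lemma~\ref{packing}) shows that few vertices need to be pushed. Second, we arrange that an edge between distant layers cannot lie on a two-coloured cycle. Palettes can then be reused periodically, so that $O(\log d)$ palettes suffice in place of $O(\log n)$.

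Inside a layer we treat paths and cycles with four edges as in \cite{amr}, and the final choice of parameters mirrors the one in \cite{ams}. Lemma~\ref{sparse} uses counting arguments familiar from work on sparse graphs, such as \cite{drange,oow}. Finding a dense minor by contracting small trees around random roots is an idea used by K\"uhn and Osthus \cite{ko} for graphs of large girth.

\section{Preliminaries}

Graphs are finite and simple, and logarithms are binary. From now on $d\ge2$ is an integer, $G$ is an $n$-vertex graph with $\nabla_3(G)\le d$, and
\[
 K:=\lceil\log(512d^4)\rceil\ge13 .
\]
A \defin{fork} is a three-vertex path $uvw$ in $G$. Its \defin{centre} is $v$ and its \defin{ends} are $u$ and $w$; the forks $uvw$ and $wvu$ are the same. An \defin{arm} is a fork in which one end is designated the \defin{base} and the other the \defin{tip}.

\begin{obs}\label{pairs}
Let $A\subseteq V(G)$. If $m$ distinct pairs of vertices of $A$ can be assigned distinct common neighbours outside $A$, then $m\le d|A|$.
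\end{obs}

\begin{proof}
Contracting each assigned vertex into one member of its pair gives a $1$-shallow minor with $|A|$ vertices and at least $m$ edges.
\end{proof}

A pair of vertices is \defin{rich} if it has at least $8d^2$ common neighbours. Let $G^+$ be obtained from $G$ by making every rich pair adjacent. For $R\subseteq V(G)$, let $\cl(R)$ consist of $R$ and every vertex that has two $G$-neighbours in $R$ that are non-adjacent in $G^+$. Note that $R\subseteq R'$ implies $\cl(R)\subseteq\cl(R')$. For $X\subseteq V(G)$, an \defin{$X$-spider} is a star subgraph of $G$ with at most $2d+1$ vertices such that at least $2d$ vertices of $X$ have a neighbour in it.

\begin{lem}\label{sparse}
For every $X\subseteq V(G)$,
\begin{enumerate}[(i)]
\item $G^+[X]$ has at most $5d|X|$ edges;
\item $|\cl(X)|\le9d^3|X|$; and
\item every set of vertex-disjoint $X$-spiders has at most $2|X|$ members.
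\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $G[X]$ has at most $d|X|$ edges, it suffices to show that the graph of rich pairs is $4d$-degenerate. Suppose that each vertex of a non-empty set $A$ is in more than $4d$ rich pairs inside $A$. Assign distinct common neighbours outside $A$ to these pairs, one at a time, for as long as possible. Let $B$ consist of $A$ and the assigned vertices. By Observation~\ref{pairs}, at most $d|A|$ pairs receive a vertex, so $|B|\le2d|A|$.

Fewer than $|A|/2$ vertices lie in more than $4d$ pairs that received a vertex. Each other vertex of $A$ lies in a rich pair that received nothing, and all common neighbours of that pair are in $B$. The degrees in $G[B]$ therefore sum to more than $8d^2|A|/2\ge2d|B|$, a contradiction.

(ii) Let each vertex of $\cl(X)\setminus X$ select a non-rich pair of its neighbours in $X$. No pair is selected more than $8d^2$ times, and by Observation~\ref{pairs} at most $d|X|$ different pairs are selected.

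(iii) At most $|X|$ of the spiders meet $X$. If $s$ of them avoid $X$, then contracting these shows that $2ds\le d(s+|X|)$, so $s\le|X|$.
\end{proof}

A set of forks is \defin{$(\Delta,b)$-light} if each vertex lies in at most $\Delta^2$ of its forks and at most $b$ of its forks have any given pair of ends. The exponents in our theorems come from the following lemma, whose proof is postponed to Section~\ref{bounding}.

\begin{lem}\label{packing}
Let $0<\varepsilon\le1$, and let $b\le\Delta$ be positive integers with $\Delta\ge122/\varepsilon^2$. Let $\F$ be a $(\Delta,b)$-light set of forks whose ends lie in a non-empty set $A$. If $|\F|\ge\varepsilon\Delta^2|A|$, then
\[
 d\ge2^{-21}\varepsilon^3\sqrt{\Delta^3/b}.
\]
\end{lem}

We also need the Lov\'asz Local Lemma \cite[Lemma~5.1.1]{as}. It concerns finitely many events $E$, each independent of all the others outside a set $D(E)$. If there are numbers $x_E\in[0,1)$ with $\Pr(E)\le x_E\prod_{E'\in D(E)}(1-x_{E'})$ for all $E$, then with positive probability no event occurs. We use it in the following form.

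\begin{lem}\label{lll}
Let each element of a finite set $U$ have a list of $k$ colours. Let $\mathcal B$ be a set of non-empty forests with vertices in $U$ and no isolated vertices, and give each $F\in\mathcal B$ the \defin{weight} $(4/k)^{|E(F)|}$. Suppose that, for each $v\in U$, the forests containing $v$ have total weight at most $1/2$. Then $U$ can be coloured from the lists so that each $F\in\mathcal B$ has an edge whose ends get different colours.
\end{lem}

\begin{proof}
Choose the colours uniformly and independently, and let $x_F$ be the weight of $F$. All edges of $F$ are monochromatic with probability at most $k^{-|E(F)|}$. The product of $1-x_{F'}$ over the forests $F'$ that meet $F$ is at least $2^{-|V(F)|}\ge4^{-|E(F)|}$, so the Local Lemma applies.
\end{proof}

\section{The Proof}

Given a function $\ell:V(G)\to\{0,1,2,\ldots\}$, we call $\ell(v)$ the \defin{level} of $v$. We write $X_i:=\{v:\ell(v)\ge i\}$ and call $L_i:=X_i\setminus X_{i+1}$ \defin{layer} $i$. A fork with centre $v$ is \defin{steep} if its ends can be named $u$ and $w$ so that
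\[
 \ell(u)>\ell(v)+K\qquad\text{and}\qquad\ell(w)\ge\ell(v)-K .
\]

\begin{lem}\label{layers}
Let $b\le\Delta$ be positive integers with $\Delta^3\ge2^{70}d^2b$. Then there are a level function $\ell$ and, for each $i$, a $(\Delta,b)$-light set $\F_i$ of forks with both ends in $L_i$, such that
\begin{enumerate}[(a)]
\item for each $w\in L_i$, there are at most $17dK$ vertices $u\in X_i$ such that $u$ and $w$ are adjacent or are the ends of a steep fork; and
\item each fork with both ends in $L_i$ and centre of level at most $i$ either belongs to $\F_i$ or has the same ends as $b$ forks of $\F_i$.
\end{enumerate}
\end{lem}

\begin{proof}
We build $\ell$ by raising vertices one at a time. For each $i\ge0$ we maintain a $(\Delta,b)$-light set $\F_i$ of forks with both ends in $X_i$, and a set $\mathcal P_i$ of vertex-disjoint $X_{i+K+1}$-spiders. Initially all levels are $0$ and all these sets are empty. Let $R_i$ consist of $X_{i+K+1}$ and the vertices of the spiders in $\mathcal P_i$. Let $Y_i$ consist of
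\begin{enumerate}[(Y1)]
\item the vertices of $X_i$ that have degree more than $160d$ in $G^+[X_i]$;
\item the vertices of $\cl(R_i)$; and
\item the vertices that lie in exactly $\Delta^2$ forks of $\F_i$.
\end{enumerate}
For as long as possible, make one of the following moves: add a fork to some $\F_i$ or a spider to some $\mathcal P_i$, subject to the conditions above; or take some $v\in Y_i$ with $\ell(v)\le i$ and set $\ell(v):=i+1$.

No move removes a vertex from any $X_i$. Hence the sets $\F_i$ and $\mathcal P_i$ remain valid, and no move removes a vertex from any $Y_i$. In particular, a vertex of level $j\ge1$ always belongs to $Y_{j-1}$.

Let $n_i:=n/2^i$. We claim that $|X_i|\le n_i$ for all $i$ at all times. This holds initially. Suppose that it holds before some move.
\begin{itemize}
\item By Lemma~\ref{sparse}(i), (Y1) contributes at most $n_i/16$ vertices to $Y_i$.
\item By Lemma~\ref{sparse}(iii), $|R_i|\le(4d+3)n_{i+K+1}\le6d\,n_{i+K+1}$. By Lemma~\ref{sparse}(ii), (Y2) then contributes at most $54d^4n_{i+K+1}\le n_i/16$ vertices.
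\item Lemma~\ref{packing} with $\varepsilon=1/24$ gives $|\F_i|\le\Delta^2n_i/24$, since $\Delta>122\cdot24^2$ and $2^{-21}24^{-3}2^{35}>1$. So (Y3) contributes at most $3|\F_i|/\Delta^2\le n_i/8$ vertices.
\end{itemize}
Thus $|Y_i|\le n_i/4$ before the move. For $j\ge1$, each vertex that is in $X_j$ after the move was in $\bigcup_{i\ge j-1}Y_i$ before it. This union has size at most $\sum_{i\ge j-1}n_i/4=n_j$, which proves the claim.

By the claim, no level exceeds $\log n$, so the process stops. At that point every $\F_i$ and every $\mathcal P_i$ is maximal, and
\begin{equation}\label{closed}
 Y_i\subseteq X_{i+1}\qquad\text{for all } i\ge0 .
\end{equation}

To prove (a), note first that a vertex of $L_j$ has at most $160d$ neighbours in $G^+[X_j]$, by (Y1) and \eqref{closed}. It remains to consider steep forks $uvw$ with $uw\notin E(G^+)$. Name the ends as in the definition and let $i:=\ell(v)$. Then $u\in X_{i+K+1}\subseteq R_i$, and $v\notin\cl(R_i)$ by \eqref{closed}. It follows that neither $v$ nor $w$ is in $R_i$. Hence
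\[
 i-K\le\ell(w)\le i+K<\ell(u).
\]
So this pair is counted in (a) only for $w$, and for a given $w$ there are at most $2K+1$ possible values of $i$.

For given $w$ and $i$, there are fewer than $2d$ possible vertices $u$. Otherwise $w$, together with one centre $v$ for each of $2d$ such vertices, would form an $X_{i+K+1}$-spider disjoint from $R_i$, contrary to the maximality of $\mathcal P_i$. The total in (a) is therefore at most $160d+2d(2K+1)\le17dK$.

To prove (b), consider a fork with both ends in $L_i$ and centre of level at most $i$. By \eqref{closed}, each of its vertices lies in fewer than $\Delta^2$ forks of $\F_i$. Since $\F_i$ is maximal, either this fork is in $\F_i$ or $b$ forks of $\F_i$ have the same ends. Finally, discard from $\F_i$ the forks with an end outside $L_i$. This does not affect (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shallow}]
We may assume that $d$ is large. Let
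\[
 b:=\lceil d^{4/7}K^{-9/7}\rceil\qquad\text{and}\qquad\Delta:=\lceil(2^{70}d^2b)^{1/3}\rceil ,
\]
so that $b\le\Delta\le d$, and apply Lemma~\ref{layers}. Let $S$ be the graph on $V(G)$ in which two vertices are adjacent if they are adjacent in $G$, or are the ends of a steep fork, or are the ends of $b$ forks of some $\F_i$. Each vertex of $L_i$ has at most
\[
 N:=17dK+\Delta^2/b
\]
neighbours in $S[X_i]$. Put
\[
 M:=48bK\qquad\text{and}\qquad k:=\lceil32(N+KM^2)\rceil .
\]
Then $\Delta^2/k\le b$. Both $\Delta^2/b$ and $K^3b^2$ are $O(d^{8/7}K^{3/7})$, so $k=O(d^{8/7}K^{3/7})$.

Take disjoint palettes $\Phi_0,\ldots,\Phi_{2K}$ of $2k$ colours each. Layer $i$ will use the palette whose index is $i\bmod(2K+1)$. The total number of colours is $2k(2K+1)=O(d^{8/7}\log^{10/7}d)$, as required.

We colour the layers from the highest to the lowest. A fork is \defin{problematic} if its ends have received the same colour. Two forks are \defin{consecutive} if their union is a path or a cycle with four edges. Such forks have a common end and different centres. We will colour $L_i$ so that the following hold.
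\begin{enumerate}[(C1)]
\item The colouring of $X_i$ is proper in $S[X_i]$.
\item If $i\le j\le i+K$ and two consecutive problematic forks of $\F_j$ have their centres in $L_i$, then these centres get different colours.
\item Each vertex is an end of at most $M$ problematic forks of $\F_i$, and the problematic forks of $\F_i$ with any given centre have at most $M$ distinct ends in total.
\end{enumerate}

Suppose that this has been done for all layers above $L_i$. Give each $v\in L_i$ a list of $k$ colours from its palette that are not used by its $S$-neighbours in $X_{i+1}$. This is possible because $N\le k$. We apply Lemma~\ref{lll} with $U=L_i$ and four types of forests. For each type, we bound the total weight of the forests containing a fixed vertex $v$.

\medskip\noindent\emph{Type 1.} Take each edge of $S[L_i]$, as a one-edge forest. The weight at $v$ is at most $4N/k$.

\medskip\noindent\emph{Type 2.} Take the one-edge forest on each pair of centres that (C2) requires to differ for some $j>i$. The problematic forks of $\F_j$ are already known. By (C3) for layer $j$, the vertex $v$ is in at most $M^2$ such pairs for each $j$. The weight at $v$ is at most $4KM^2/k$.

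\medskip\noindent\emph{Type 3.} For consecutive forks $xyz$ and $zy'x'$ of $\F_i$ with centres $y,y'\in L_i$, take the forest with edges $xz$, $zx'$ and $yy'$. It has three edges if $x\ne x'$ and two if $x=x'$. There are at most $\Delta^2$ choices for a fork containing $v$. There are then at most $2\Delta^2$ choices for the other fork in the first case, and at most $b$ in the second. The weight at $v$ is at most
\[
 2\Delta^4(4/k)^3+\Delta^2b(4/k)^2\le144b^2/k\le1/8 .
\]

\medskip\noindent\emph{Type 4.} We define \defin{test graphs}, with vertices in $L_i$, by listing their edges. For $y\in V(G)$, the graph $J_y$ has an edge $xz$ for each fork $xyz\in\F_i$. For $x\in L_i$ and each integer $s$ with $1\le2^s\le b$, the star $J_{x,s}$ has an edge $xz$ whenever the number of forks of $\F_i$ with ends $x$ and $z$ is in $[2^s,2^{s+1})$. Each fork with end $v$ puts $v$ into three test graphs, so $v$ lies in at most $3\Delta^2$ of them.

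For a test graph $J$ with $m$ edges, take all forests in $J$ with exactly $r:=\lceil22m/k\rceil+K$ edges. Their total weight is at most
\[
 \binom mr\Big(\frac4k\Big)^r\le\Big(\frac{4em}{kr}\Big)^r\le2^{-K}.
\]
The weight at $v$ is therefore at most $3\Delta^22^{-K}\le1/8$.

\medskip
Types 1 and 2 together contribute at most $1/8$, so Lemma~\ref{lll} gives a colouring of $L_i$. The lists and Type~1 ensure (C1), and Types 2 and 3 ensure (C2).

For (C3), Type~4 ensures that a forest of monochromatic edges in an $m$-edge test graph has at most $22m/k+K$ edges. Applied to a spanning forest of the monochromatic edges of $J_y$, this shows that the problematic forks of $\F_i$ with centre $y$ have at most $44\Delta^2/k+2K\le M$ ends. Applied to the stars $J_{x,s}$, it shows that the number of problematic forks of $\F_i$ with end $x$ is at most
\[
 \sum_s2^{s+1}\Big(\frac{22|E(J_{x,s})|}{k}+K\Big)\le\frac{44\Delta^2}{k}+4bK\le M .
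\]
Thus (C3) holds, and all layers can be coloured.

The final colouring is proper on $S$, and hence on $G$. Suppose that some cycle $C$ receives only two colours, which must then alternate along $C$.

Assume first that $C$ has an edge $vu$ with $\ell(u)>\ell(v)+K$, and choose one with $\ell(v)$ minimum. Let $w$ be the other neighbour of $v$ on $C$. By minimality, $\ell(w)\ge\ell(v)-K$. So $uvw$ is steep and $uw\in E(S)$. This is impossible, because $u$ and $w$ have the same colour.

Levels therefore change by at most $K$ along each edge of $C$. Two vertices that are two steps apart on $C$ use the same palette and have levels differing by at most $2K$, so they lie in the same layer. Hence $C$ alternates between layers $L_i$ and $L_j$, for some $i\le j\le i+K$. Take consecutive forks in $C$ with ends in $L_j$ and centres in $L_i$. Both are problematic, so the ends of neither fork are adjacent in $S$. By Lemma~\ref{layers}(b), both belong to $\F_j$. Their centres have the same colour, which contradicts (C2).
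\end{proof}

For the strong $2$-colouring number we must also control forks whose ends are in different layers.

\begin{proof}[Proof of Theorem~\ref{scol}]
Let $\eta:=1/(72(K+1))$, let $\Delta:=2\lceil c_0d^{2/3}K^2\rceil$ for a large absolute constant $c_0$, and let $a:=\Delta^2/2$.

Run the process in the proof of Lemma~\ref{layers}, with the sets $\F_i$ replaced by sets $\A_{i,h}$ for $i\ge0$ and $0\le h\le K$. The set $\A_{i,h}$ consists of arms with base in $X_i$ and tip in $X_{i+h}$, subject to three conditions:
\begin{itemize}
\item no two of its arms have both the same base and the same tip;
\item each vertex is the base or centre of at most $a$ of its arms; and
\item each vertex is the tip of at most $2^ha$ of its arms.
\end{itemize}
In place of (Y3), put a vertex into $Y_i$ if, for some $h$, it is the base or centre of exactly $a$ arms of $\A_{i,h}$, or the tip of exactly $2^ha$ arms of $\A_{i-h,h}$.

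The sets $Y_i$ still only grow. So the proofs of termination, of \eqref{closed} and of Lemma~\ref{layers}(a) are unchanged, provided that the new rule contributes at most $n_i/8$ vertices to $Y_i$ whenever $|X_j|\le n_j$ for all $j$. It is enough to show that
\begin{equation}\label{arms}
 |\A_{i,h}|\le3\eta an_i ,
\end{equation}
since the contribution is then at most $(K+1)(6\eta+3\eta)n_i=n_i/8$.

Suppose that \eqref{arms} fails, and let $m:=n_{i+h}\ge|X_{i+h}|\ge1$. We build a subset $\A'\subseteq\A_{i,h}$ in steps, starting from the empty set. Call an arm of $\A_{i,h}\setminus\A'$ \defin{available} if fewer than $a$ arms of $\A'$ have the same tip. While $|\A'|<\eta am$, at most $\eta m$ vertices are tips of $a$ arms of $\A'$. These vertices are tips of at most $\eta m2^ha=\eta an_i$ arms of $\A_{i,h}$. So more than $\eta an_i$ arms are available, and some vertex of $X_i$ is the base of more than $\eta a$ of them. Add all available arms with this base to $\A'$. They have distinct tips, so no vertex becomes the tip of more than $a$ arms of $\A'$.

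After at most $\lceil m\rceil\le2m$ steps we have $|\A'|\ge\eta am$. The forks underlying $\A'$ form a $(\Delta,2)$-light set of size at least $\eta\Delta^2m/4$, and their ends lie in a set of at most $3m$ vertices. Lemma~\ref{packing} with $\varepsilon=\eta/12$ gives $d=\Omega(\Delta^{3/2}/K^3)$, which is false for large $c_0$. This proves \eqref{arms}.

Now order $V(G)$ by decreasing level, breaking ties arbitrarily, and let $w\in L_i$. Suppose that $w$ reaches $u$ through a later common neighbour $v$, so that $\ell(v)\le i\le\ell(u)$. If $\ell(u)>i+K$, then $uvw$ is steep. Otherwise, let $h:=\ell(u)-i$. By \eqref{closed}, we have $v,w\notin Y_i$ and $u\notin Y_{i+h}$. By maximality, $\A_{i,h}$ then contains an arm with base $w$ and tip $u$. For each $h$, this happens for at most $a$ vertices $u$. So $w$ reaches at most
\[
 1+17dK+(K+1)a=O(d^{4/3}\log^5d)
\]
vertices.
\end{proof}

\section{Bounding the Size of a Light Set}\label{bounding}

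It remains to prove Lemma~\ref{packing}. We first turn the forks into a graph $\Gamma$ whose degrees are of order $\Delta$. We then use the forks a second time to merge the vertices of $\Gamma$ into random groups, while keeping many of its edges distinct.

\begin{lem}\label{gamma}
Let $b\le\Delta$ be positive integers, and let $\F$ be a $(\Delta,b)$-light set of forks with ends in $A$. Then there are a graph $\Gamma$ on $A$ and a partial map $f:V(G)\to A$ such that
\begin{enumerate}[(i)]
\item $\Gamma$ has maximum degree at most $2\Delta$ and at least $|\F|/(4\Delta)$ edges; and
\item each edge of $\Gamma$ joins the ends of a fork $uvw$ of $G$ with $w=f(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with no edges, and call a vertex \defin{full} once its degree in $\Gamma$ is at least $\Delta$. Process the vertices $v$ of $G$ one by one. Let $T$ be the set of $G$-neighbours of $v$ in $A$ that are not yet full, and skip $v$ if $T$ is empty. Choose $w\in T$ with the largest number $g$ of $\Gamma$-non-neighbours in $T\setminus\{w\}$. Set $f(v):=w$, and join $w$ to $g_v:=\min\{g,\Delta\}$ of these non-neighbours. Only vertices that are not full gain edges, and each gains at most $\Delta$ at a time. So the maximum degree stays below $2\Delta$.

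Call a fork of $\F$ with centre $v$ \defin{open} if, just before $v$ is processed, its ends are in $T$ and are non-adjacent in $\Gamma$. There are at most $\Delta g_v$ open forks with centre $v$. This is clear if $g_v=\Delta$. Otherwise $g=g_v<\Delta$ and $|T|\le\Delta+g<2\Delta$, so $T$ has at most $|T|g/2\le\Delta g_v$ non-adjacent pairs.

Let $m$ be the final number of edges. There are at most $\Delta m$ open forks. In the final graph, every other fork of $\F$ has a full end or has adjacent ends. There are at most $2m/\Delta$ full vertices, so
\[
 |\F|\le\Delta m+\Delta^2\cdot\frac{2m}{\Delta}+bm\le4\Delta m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{packing}]
If some vertex of $A$ is an end of fewer than $\varepsilon\Delta^2$ forks of $\F$, remove it from $A$ and remove those forks. Afterwards $|\F|>\varepsilon\Delta^2|A|$, so $A$ is still non-empty. We may therefore assume that each vertex of $A$ is an end of at least $\varepsilon\Delta^2$ forks of $\F$. In this proof, all arms are obtained from forks of $\F$.

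Take $\Gamma$ and $f$ from Lemma~\ref{gamma}, and let
\[
 m:=|E(\Gamma)|\ge\frac{|\F|}{4\Delta}\ge\frac{\varepsilon\Delta|A|}{4}.
\]
For each edge of $\Gamma$, fix a triple $(u,v,w)$ as in Lemma~\ref{gamma}(ii). A \defin{link} consists of one of these triples, a \defin{left arm} $uxr$ with base $u$, and a \defin{right arm} $wyr'$ with base $w$. Its \defin{left side} is $\{u,x,r\}$ and its \defin{right side} is $\{v,w,y,r'\}$. A link is determined by its left and right arms, and there are at least $\varepsilon^2\Delta^4m$ links.

Let $Q:=\sqrt{b\Delta^3}\le\Delta^2$. Two vertices are \defin{close} if they are equal or more than $Q$ forks of $\F$ contain both. Each vertex is close to at most $1+2\Delta^2/Q\le3\Delta^2/Q$ vertices. A link is \defin{clean} if its sides are disjoint, $r$ is close to no vertex of the right side, and $r'$ is close to no vertex of the left side.

We first show that many links are clean. To count the links that fail one of the conditions on closeness, choose the edge of $\Gamma$, one arm, a vertex on the side of that arm, a vertex close to it, and an arm on the other side with that close vertex as its tip. This gives at most
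\[
 m\cdot\Delta^2\cdot7\cdot\frac{3\Delta^2}{Q}\cdot b\le21\Delta^3m
\]
links, since $b/Q\le1/\Delta$.

In any other link that is not clean, $x\in\{v,w,y\}$ or $y=u$. In each of the cases $x=v$, $x=w$ and $y=u$, one arm determines the base of the other; in the first case we use $w=f(x)$. Each of these cases gives at most $2|\F|\Delta^2$ links. The case $x=y$ gives at most $2|\F|\cdot2\Delta^2$ links. These numbers sum to $10|\F|\Delta^2\le40\Delta^3m$. As $\Delta\ge122/\varepsilon^2$, the number of clean links is at least
\begin{equation}\label{clean}
 \varepsilon^2\Delta^4m-61\Delta^3m\ge\tfrac12\varepsilon^2\Delta^4m .
\end{equation}

Let $\theta:=1/40$. Independently, make each vertex of $A$ a \defin{root} with probability $p:=\theta\sqrt{b/\Delta}$, and make each arm \defin{active} with probability $\alpha:=\theta/Q$. Note that $p\alpha=\theta^2/\Delta^2$. A clean link is \defin{selected} if $r$ and $r'$ are roots and both its arms are active. This has probability $\theta^4/\Delta^4$. A selected link \defin{succeeds} if none of the following events occurs. For each event, we bound its probability conditioned on the link being selected.

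\begin{enumerate}[(B1)]
\item \emph{A vertex of the link other than $r$ and $r'$ is a root.} This has probability at most $5p\le5\theta$.

\item \emph{A vertex of the link lies in an active arm whose tip is a root other than $r$ and $r'$.} Each vertex lies in at most $2\Delta^2$ arms, so this has probability at most $7\cdot2\Delta^2p\alpha=14\theta^2$.

\item \emph{A vertex of the left side lies in an active arm with tip $r'$, or a vertex of the right side lies in an active arm with tip $r$.} Since the link is clean, there are at most $Q$ such arms for each vertex, and none of them is an arm of the link. So this has probability at most $7Q\alpha=7\theta$.

\item \emph{Another link has an active left arm with tip $r$ and an active right arm with tip $r'$.} Given one arm of such a link, there are at most $2\Delta b$ choices for the other. So at most $4\Delta b$ such links share one arm with ours, and at most $\Delta^2\cdot2\Delta b$ share neither. The probability is at most $4\Delta b\alpha+2\Delta^3b\alpha^2\le4\theta+2\theta^2$.
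\end{enumerate}

These bounds sum to $16\theta+16\theta^2<1/2$. By \eqref{clean}, the expected number of successful links is at least
\begin{equation}\label{success}
 \frac{\varepsilon^2\theta^4m}{4}\ge\frac{\varepsilon^3\theta^4\Delta|A|}{16}.
\end{equation}

Finally, we construct the minor. Each root \defin{claims} itself and all vertices of the active arms that have it as their tip. A vertex claimed by exactly one root takes that root as its label. If $v$ is unclaimed, and $f(v)$ is defined and claimed by exactly one root, then $v$ takes that root as its label. All other vertices are unlabelled.

For a root $r$, let $B_r$ be the set of vertices joined to $r$ by a path with at most three edges, all of whose vertices have label $r$. The non-empty sets $B_r$ are disjoint and induce connected subgraphs of radius at most $3$. Contracting them gives a $3$-shallow minor $H$ with at most one vertex for each root.

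Consider a successful link. Its sides are disjoint and (B1)--(B3) do not occur. So no root other than $r$ claims a vertex of its left side, and no root other than $r'$ claims a vertex of its right side. Hence $u,x,r\in B_r$ and $w,y,r'\in B_{r'}$. The vertex $v$ is either claimed by $r'$ alone, or is unclaimed and inherits the label of $f(v)=w$. In both cases $v\in B_{r'}$. The edge $uv$ therefore joins $B_r$ to $B_{r'}$.

Since (B4) does not occur for a successful link, at most two successful links produce the same edge of $H$ in this way. Taking expectations in $|E(H)|\le d|V(H)|$ and using \eqref{success}, we obtain
\[
 \frac{\varepsilon^3\theta^4\Delta|A|}{32}\le dp|A|=d\theta\sqrt{b/\Delta}\,|A| .
\]
As $\theta^3/32>2^{-21}$, this gives $d\ge2^{-21}\varepsilon^3\sqrt{\Delta^3/b}$.
\end{proof}

\end{document}
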